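\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\Od}{Od}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Parity of the coefficients of almost all eta-quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every positive integer $t$ with at most two exceptions, the $t$-multipartition function is even on a set of positive upper density, although for odd $t$ it is even on no arithmetic progression. More generally, at each level prime to 6, almost all eta-quotients have even coefficients of positive upper density. Almost all of those with positive weight also have $\gg x/\log x$ odd coefficients up to $x$, for arbitrarily large $x$.

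For integral weight and level a power of a prime $\ell>3$ with $\ell\not\equiv5\pmod 8$, the even coefficients have positive lower density without exception. The proofs rest on a Hecke relation that links any two weakly holomorphic forms modulo 2 of the same squarefree level. The case of the ordinary partition function remains open.
\end{abstract}

\section{Introduction}

Set $f_j:=\prod_{i\ge1}(1-q^{ji})$. An integer vector $r=(r_\delta)_{\delta\mid N}$ defines an \emph{eta-quotient} of level $N$ and weight $\frac12\sum r_\delta$. We write it without its leading power of $q$, as
$$F_r:=\prod_{\delta\mid N}f_\delta^{r_\delta}=\sum_{n\ge0}c_r(n)q^n.$$
Let $\Ev_r(x)$ and $\Od_r(x)$ count the $n\le x$ for which $c_r(n)$ is even and odd, respectively. The \emph{odd density} of $F_r$ is $\lim\Od_r(x)/x$, if the limit exists. A series is \emph{lacunary} when its odd density is zero.

The basic examples are the multipartition functions, $1/f_1^t=\sum p_t(n)q^n$, with $p_1(n)=p(n)$ the number of partitions of $n$. Parkin and Shanks \cite{PS} predicted that $p(n)$ has odd density $1/2$, and Judge, Keith and Zanello \cite{JKZ} predicted the same for $p_t(n)$ with $t$ odd. The main conjecture of Keith and Zanello \cite{KZ} covers all eta-quotients. Among other things, it asserts that the odd density exists, never exceeds $1/2$, and equals $1/2$ unless the coefficients are even throughout some arithmetic progression.

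Thus every eta-quotient should have a positive proportion of even coefficients. To our knowledge, this has been proved only by finding a progression on which the series is lacunary, usually through Serre's theorem on holomorphic modular forms \cite{Serre}; see \cite{CMSZ,KZ}. Such progressions need not exist. For odd $t$, the function $p_t(n)$ is even on no progression, by Radu \cite{Radu} for $t=1$ and by Ahlgren and Kim \cite[Example 1]{AK} in general. The bounds available in that situation fall short of the conjectures by a power of $x$.

The table compares those bounds with ours. In the last three rows the level is prime to 6, and an asterisk marks a bound that holds for arbitrarily large $x$.

\begin{center}\small
\begin{tabular}{|c|c|c|c|}
\hline Series & Even coefficients & Odd coefficients & Source\\
\hline $p(n)$ & $\gg\frac{x^{3/4}}{\log x\log\log x}$ & $\gg\frac{x^{3/4}}{\log x\log\log x}$ & Wang \cite{Wang}\\
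\hline any $F_r\not\equiv1$ & not $O(\sqrt x)$ & $\gg\frac{\sqrt x}{\log\log x}$ & \cite{Zeven}, \cite{BGS}\\
\hline $p_t(n)$, all but two $t$ & $\gg x$ $(*)$ & & Theorem \ref{multi}\\
\hline integral weight, $N=\ell^k$, $\ell\not\equiv5\ (8)$ & $\gg x$ & & Theorem \ref{primepower}\\
\hline almost all $F_r$ & $\gg x$ $(*)$ & & Theorem \ref{even}\\
\hline almost all $F_r$ of positive weight & & $\gg\frac{x}{\log x}$ $(*)$ & Theorem \ref{odd}\\
\hline
\end{tabular}
\end{center}
\medskip

Our method plays two forms against each other. Modulo 2 and at squarefree level, the principal parts of a form $g$ at all the cusps can be recorded as a single Hecke operator $\cP(g)$. Hecke operators commute, so
$$\cP(g_2)\,g_1+\cP(g_1)\,g_2$$
has no poles. Its $n$th coefficient is a sum of boundedly many coefficients of $g_1$ and $g_2$. If both forms were almost always odd, the number of terms would have to be even for almost all $n$. If both had very few odd coefficients, the holomorphic form above would be annihilated by the Hecke operators. Either conclusion is so restrictive that one exceptional form leaves little room for others.

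The closest earlier result is \cite[Proposition 5]{JKZ}, which deduces from an explicit identity that if $p(n)$ has odd density 1, then $p_5(n)$ has odd density $4/5$. This is essentially the case $(s,t)=(1,5)$ of Theorem \ref{multi}. The identities of \cite{JKZ} were extended in \cite{JZ,Chen} and used in \cite{Zded} to transfer positive odd density between multipartition functions. Wang \cite{Wang} also obtains even values from congruences with an odd number of terms, but the length of his congruences grows with $x$.

We do not prove that any eta-quotient has positive odd density, which is the problem singled out in \cite{KZ}. Nor can we locate our exceptions, and $p(n)$ may be one of them.

Section \ref{listing} states the theorems, and Section \ref{back} collects background. Section \ref{principal} constructs $\cP$. Sections \ref{levelone} through \ref{oddsec} contain the proofs, arranged by level, and the last section lists open problems.

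\section{Main Theorems}\label{listing}

\noindent\emph{Case $N=1$:}

\begin{theorem}\label{multi}
Let $s<t$ be odd positive integers, either both divisible by 3 or both prime to 3. Then, for an absolute constant $c>0$,
$$\liminf_{x\to\infty}\frac1x\#\{n\le x: p_s(n)p_t(n)\text{ is even}\}\ge\frac{c}{t^2\log t}.$$
Consequently, for all $t\ge1$ with at most two exceptions, $p_t(n)$ is even on a set of positive upper density.
\end{theorem}

\noindent\emph{Case $N=\ell^k$:}

\begin{theorem}\label{primepower}
Let $\ell>3$ be a prime with $\ell\not\equiv5\pmod8$. Every eta-quotient $F_r$ of integral weight whose level is a power of $\ell$ satisfies $\liminf\Ev_r(x)/x>0$.
\end{theorem}

For example, this applies to $f_7^a/f_1^b$ whenever $a\equiv b\pmod2$.

\medskip
\noindent\emph{Case of general $N$:}

Let $d(N)$ be the number of divisors of $N$. A subset of $\Z^{d(N)}$ is \emph{negligible} if it has $o(X^{d(N)})$ elements in $[-X,X]^{d(N)}$. ``Almost all'' means all outside a negligible set.

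\begin{theorem}\label{even}
Let $N$ be prime to 6. For almost all $r$,
$$\limsup_{x\to\infty}\Ev_r(x)/x>0.$$
For almost all $r$ of integral weight, the same holds with $\liminf$ in place of $\limsup$.
\end{theorem}

\begin{theorem}\label{odd}
Let $N$ be prime to 6. For almost all $r$ of positive weight,
$$\limsup_{x\to\infty}\frac{\Od_r(x)}{x/\log x}>0.$$
\end{theorem}

Theorem \ref{odd} goes well beyond the holomorphic range. For instance, $f_1^af_\ell^b$ has positive weight when $a+b>0$, but it has a pole at a cusp unless both $a+\ell b\ge0$ and $\ell a+b\ge0$.

\begin{remark}
The proofs allow each $\limsup$ to be taken along any sequence $x_i\to\infty$ fixed in advance. Also, since $f_{2\delta}\equiv f_\delta^2\pmod2$, the first assertion of Theorem \ref{even} extends at once to every $N$ prime to 3.
\end{remark}

\section{Background}\label{back}

From here on, all series are reduced modulo 2. For odd $m$ and $g=\sum b(n)q^n$, put
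$$U_mg=\sum b(mn)q^n,\qquad V_mg=g(q^m),\qquad T_m=\sum_{d\mid m}V_dU_{m/d}.$$
The coefficient of $q^n$ in $T_mg$ is $\sum_{d\mid(m,n)}b(mn/d^2)$. We have $T_mT_{m'}=T_{mm'}$ for coprime $m,m'$, and $T_pT_{p^i}=T_{p^{i+1}}+T_{p^{i-1}}$ for a prime $p$ and $i\ge1$.

The next lemma says that a nondegenerate power sum rarely exhibits much cancellation. The idea of applying Szemer\'edi's theorem to linear recurrences goes back at least to B\'ezivin \cite{Bez}.

\begin{lemma}\label{szem}
Let $K$ be a field with a real valuation $v$. Let $y_1,\dots,y_s\in K^\times$ have equal valuations, and suppose that no $y_i/y_{i'}$ with $i\ne i'$ is a root of unity. Given $\epsilon>0$, there exist $C$ and $L$ with the following property. For all $\lambda_1,\dots,\lambda_s\in K$, not all zero, the inequality
$$v\Big(\sum_i\lambda_iy_i^\tau\Big)\le C+\min_iv(\lambda_iy_i^\tau)$$
fails for at most $\epsilon L$ values of $\tau$ in any interval of $L$ consecutive integers.
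\end{lemma}

\begin{proof}
After dividing by $y_1$, we may assume that $v(y_i)=0$ for all $i$. By Szemer\'edi's theorem \cite{Sz}, choose $L$ so that any more than $\epsilon L$ out of $L$ consecutive integers contain an $s$-term progression. For $1\le h\le L$, the Vandermonde determinant of $y_1^h,\dots,y_s^h$ is nonzero. Let $C$ be the largest valuation of these determinants. By Cramer's rule, the inequality holds for at least one term of any $s$-term progression with difference $h\le L$.
\end{proof}

\subsection{Modular functions modulo 2}

Let $\nu\in\{1,3\}$ and $\kappa=8\nu$. Every unit modulo $\kappa$ is its own inverse. Let $N$ be prime to $\kappa$, and call a prime \emph{good} if it does not divide $\kappa N$.

Write $\Delta=qf_1^{24}$. Since $E_4\equiv1\pmod2$, the $j$-invariant reduces to $j=1/\Delta$, and a modular form of weight divisible by 4 has the same reduction as a modular function. Let $u$ be the reduction of $\eta(\nu z)^{24/\nu}$. Then
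$$u=q+q^{1+\kappa}+\cdots\in q\,\F_2[[q^\kappa]],\qquad u^\nu=\Delta(q^\nu).$$
Define
$$K_N^0=\F_2\big(\Delta(q^{\nu\delta}):\delta\mid N\big),\qquad K_N=\F_2\big(u(q^\delta):\delta\mid N\big).$$
By Igusa's theorem \cite{Igusa,KM}, $X_0(N)$ has good reduction at 2, and $K_N^0$ is the function field of the reduction, written in the variable $\nu z$. The Gordon--Hughes--Newman criterion \cite[Theorem 1.64]{Ono} gives $u(q^\delta)/u^\delta\in K_N^0$. Hence $K_N=K_N^0(u)$. This field has degree $\nu$ over $K_N^0$ and lies in the function field of $X_0(\nu^2N)$ modulo 2.

The zeros of $u$ are the \emph{cusps} of $K_N$, and its poles are the supersingular points. Let $R_N$ be the integral closure of $\F_2[u,u^{-1}]$ in $K_N$. We need four standard facts about this ring.

\medskip
\noindent\textbf{(F1) Dissection.} The ring $R_N$ is \'etale over $\F_2[u,u^{-1}]$, because in characteristic 2 the map $X_0(N)\to X(1)$ ramifies only over $j=0,\infty$. Therefore
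$$R_N=\bigoplus_{a\bmod\kappa}R_N(a),\qquad R_N(a)=\{u^ah^8:h\in R_N\cap K_N^0\}.$$
The summand $R_N(a)$ consists of the elements all of whose exponents are congruent to $a$ modulo $\kappa$. Let $S_N$ be the sum of the $R_N(a)$ with $a$ prime to $\kappa$.

\medskip
\noindent\textbf{(F2) Hecke operators.} For good $p$, the operator $T_p$ preserves $R_N$. If $m\mid N$ and $N/m$ has the same prime factors as $N$, then $U_m$ maps $R_N$ to $R_{N/m}$. Indeed, $T_pg$ is the trace of $V_pg$ from $K_{Np}$ to $K_N$, and $V_mU_mg$ is the trace of $g$ from $K_N$ to $V_mK_{N/m}$. In particular, $U_\ell$ preserves $R_N$ for each prime $\ell\mid N$.

\medskip
\noindent\textbf{(F3) Atkin--Lehner involutions} \cite{AL}. Let $N$ be squarefree and $Q\mid N$. The Atkin--Lehner involution of $X_0(\nu^2N)$ attached to $Q$ induces an automorphism $w_Q$ of $R_N$, with
$$w_Q\,u(q^\delta)=u\big(q^{\delta Q/(\delta,Q)^2}\big).$$
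It maps $R_N(a)$ to $R_N(aQ)$. It commutes with $T_p$ for good $p$, and with $U_\ell$ for $\ell\mid N/Q$.

The cusps of $K_N$ are exactly the places $g\mapsto\ord_q(w_Qg)$. For $\nu=3$, this uses that each cusp of $X_0(N)$ has width prime to 3 and so is totally ramified in $K_N$.

For a prime $\ell\mid N$, the sum $U_\ell g+w_\ell g$ is the trace of $w_\ell g$ to $K_{N/\ell}$, and on that field $w_\ell=V_\ell$. Hence
\begin{equation}\label{AL}
w_\ell U_\ell g=(1+V_\ell U_\ell)g+V_\ell w_\ell g.
\end{equation}
Applying $U_\ell$ gives $U_\ell w_\ell U_\ell=w_\ell$. So $U_\ell$ is invertible on $R_N$, with inverse $w_\ell U_\ell w_\ell$.

\medskip
\noindent\textbf{(F4) Supersingular poles.} A \emph{substitution} is a map $\sigma:g(q)\mapsto g(\zeta q^\alpha)$, where $\zeta\in\overline{\F}_2^{\,\times}$ and $\alpha$ is a quotient of odd positive integers. Since
\begin{equation}\label{subst}
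V_dU_mg=\sum_{\zeta^m=1}g(\zeta q^{d/m}),
\end{equation}
each $T_m$ and each $U_m$ is a sum of substitutions.

Let $\Omega$ be the algebraic closure of $\F_2(j)$ in an algebraic closure of $\F_2((q))$, and let $I$ be the integral closure of $\F_2[j]$ in $\Omega$. Classically, $\Delta(\gamma z)/\Delta(z)$ is a unit in the integral closure of $\Z[1/n][j]$ when $\gamma$ is an integral upper triangular matrix of determinant $n$ \cite[Chapter 12]{Lang}. Hence $\sigma(j)/j$ is a unit of $I$ for every substitution $\sigma$.

It follows that each $u(q^\delta)$ is a unit of $R_N$, and that $R_N$ is the union of the spaces
$$R_N^b:=R_N\cap j^{-b}I\qquad(b\ge0).$$
It also follows that these spaces are stable under the $T_p$ and $U_\ell$. When $N$ is squarefree, they are stable under the $w_Q$, and therefore under the $U_\ell^{-1}$.

Fix a valuation $v$ on $\Omega$ with $v(j)=1$. Then $v\ge-b$ on $R_N^b$, and $v(\sigma\Delta)=-1$ for every substitution $\sigma$.

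\medskip
We also record a consequence of the expansion $u=q+q^{1+\kappa}+\cdots$. If $\sigma\ne\sigma'$ are substitutions whose roots of unity have order prime to $\kappa$, then
\begin{equation}\label{nondeg}
\sigma(u)/\sigma'(u)\ \text{is not a root of unity.}
\end{equation}
Otherwise the ratio would be constant, which forces $\alpha=\alpha'$ and $(\zeta/\zeta')^\kappa=1$.

Call $h\in R_N$ \emph{holomorphic} if it has no pole at any cusp. The next lemma is due to Serre \cite{Serre}.

\begin{lemma}\label{serre}
Let $h\in S_N$ be holomorphic. Then $h$ is lacunary. If $T_ph\ne0$ for some good prime $p$, then $h$ has $\gg x/\log x$ nonzero coefficients up to $x$, for all large $x$.
\end{lemma}

\begin{proof}
As a function on $X_0(\nu^2N)$ modulo 2, $h$ has poles only over $j=0$. The locus where $1/j$ is regular on the smooth model over $\Z_{(2)}$ is affine, so $h$ lifts to a function on it. Multiplying by a power of $E_4^3$ shows that $h$ is the reduction of a holomorphic modular form of integral weight. Such forms are lacunary \cite{Serre}.

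By Deligne's Galois representations and the Chebotarev theorem, a positive density of primes $p'$ satisfy $T_{p'}h=T_ph$. Suppose that $T_ph$ has a nonzero coefficient in degree $n$. Then $n\ge1$, since $T_ph$ is holomorphic and lies in $S_N$. For each such $p'\nmid n$, the coefficient of $h$ in degree $np'$ is nonzero.
\end{proof}

\subsection{Eta-quotients as modular functions}\label{normal}

Let $N$ be prime to 6, let $N_0$ be the product of its prime divisors, and put $M=N/N_0$. Given $r$, set $e=\sum\delta r_\delta$. Note that $e$ is even exactly when the weight is integral. Take $\nu=1$ if $3\mid e$, and $\nu=3$ otherwise.

The reduction $q^{\nu e/3}F_r(q^\kappa)$ of $\prod\eta(\nu\delta z)^{8r_\delta}$ lies in $R_N$. For $\nu=3$ it equals $\prod u(q^\delta)^{r_\delta}$. For $\nu=1$ it lies in $K_N$ by the Gordon--Hughes--Newman criterion, and its cube lies in $R_N$.

Put $2^\beta=\gcd(e,8)$. All exponents of this series are divisible by $2^\beta$, so by (F1) it is the $2^\beta$th power of an element of $R_N$, namely
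$$\Psi_r=\sum_{n\ge0}c_r(n)\,q^{(\kappa n+\nu e/3)/2^\beta}.$$
Let $\Psi_r^{(a)}$ be its component in $R_N(a)$. Call a unit $a$ modulo $\kappa$ \emph{admissible} if $2^\beta a\equiv\nu e/3\pmod\kappa$. An admissible class always exists. If $e$ is even, there are two admissible classes $a,a'$ with $a'\equiv5a\pmod8$.

For $g\in R_N(a)$, let $Z(g;x)$ be the number of $n\equiv a\pmod\kappa$ with $0<n\le x$ at which the coefficient of $g$ vanishes. If $a$ is admissible, then $U_M\Psi_r^{(a)}\in R_{N_0}(aM)$. Its coefficients in the degrees $n\equiv aM$ are the values of $c_r$ along an arithmetic progression. Thus, for large $x$,
\begin{equation}\label{Zbound}
Z\big(U_M\Psi_r^{(a)};x\big)\le\Ev_r(2Mx)+O(1).
\end{equation}

Finally, let $r=r_0+192\rho$ range over a coset of $192\Z^{d(N)}$. Then $\nu$, $\beta$ and the admissible classes do not change. Put $\gamma=64\nu/2^\beta$, which is a multiple of $\kappa$, and put $D=u^\gamma$. For $g\in S_N$, write
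\begin{equation}\label{family}
g_\rho=g\prod_{\delta\mid N}D(q^\delta)^{\rho_\delta}.
\end{equation}
The exponents of $D$ are divisible by $\kappa$, so $\Psi_r^{(a)}=\big(\Psi_{r_0}^{(a)}\big)_\rho$ for every unit $a$.

\section{Principal Parts as Hecke Operators}\label{principal}

In this section $N$ is squarefree. Let $\mathbb T$ be the polynomial ring over $\F_2$ in symbols $T_p$, one for each good prime. It has a basis $\{T_m\}$ indexed by the products $m$ of good primes. Put
$$\cA^+=\mathbb T[U_\ell:\ell\mid N],\qquad\cA=\mathbb T[U_\ell^{\pm1}:\ell\mid N].$$
The ring $\cA^+$ acts on all Laurent series, and $\cA$ acts on $S_N$. Grade $\cA$ by $(\Z/\kappa\Z)^\times$, giving $T_m$ the \emph{class} $m$ and $U_\ell$ the class $\ell$. For $Y\in\cA$, let $\overline Y\in\mathbb T$ be the result of setting every $U_\ell$ equal to 1.

For $g\in S_N$ and $Q\mid N$, write $w_Qg=\sum b_Q(n)q^n$. Factor each $n\ge1$ as $n'\prod_{\ell\mid N}\ell^{n_\ell}$, with $n'$ prime to $N$. Define
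$$\cP(g)=\sum_{Q\mid N}\sum_{n\ge1}b_Q(-n)\,[Q,n],\qquad[Q,n]=T_{n'}\prod_{\ell\mid Q}U_\ell^{n_\ell}\prod_{\ell\mid N/Q}U_\ell^{-1-n_\ell}.$$
Only $n$ prime to $\kappa$ contribute, so $\cP(g)\in\cA$.

\begin{proposition}\label{linear}
The map $\cP:S_N\to\cA$ is $\cA$-linear, and its kernel consists of the holomorphic elements. If $g\in R_N(a)$, then $\cP(g)$ is homogeneous of class $-aN$. In particular, $\cP(g_2)g_1+\cP(g_1)g_2$ is holomorphic for all $g_1,g_2\in S_N$.
\end{proposition}

\begin{proof}
The elements $[Q,n]$ are linearly independent, so (F3) identifies the kernel. If $g\in R_N(a)$ and $b_Q(-n)\ne0$, then $n\equiv-aQ\pmod\kappa$. The class of $[Q,n]$ is then $nN/Q\equiv-aN$.

The operator $T_p$ commutes with $w_Q$ and sends $q^{-n}$ to $q^{-pn}+q^{-n/p}$, the second term being absent if $p\nmid n$. This matches the product $T_pT_{n'}$ in $\mathbb T$.

Now let $\ell\mid N/Q$. By (F3) and \eqref{AL},
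$$w_QU_\ell g=U_\ell w_Qg,\qquad w_{Q\ell}U_\ell g=(1+V_\ell U_\ell)w_Qg+V_\ell w_{Q\ell}g.$$
The operator $1+V_\ell U_\ell$ keeps exactly the exponents prime to $\ell$. So replacing $g$ by $U_\ell g$ moves the polar terms as follows:
$$[Q,n]\mapsto[Q,n/\ell]\ \text{ if }\ell\mid n,\qquad[Q,n]\mapsto[Q\ell,n]\ \text{ if }\ell\nmid n,\qquad[Q\ell,n]\mapsto[Q\ell,\ell n].$$
Each of these is multiplication by $U_\ell$. This proves linearity, and the last assertion follows because $\cA$ is commutative.
\end{proof}

All of our results on even coefficients come from the following consequence.

\begin{proposition}\label{key}
Let $a_1,a_2,c$ be units modulo $\kappa$, and let $g_i\in R_N(a_i)$. Suppose that $Y_1,Y_2\in\cA$ are homogeneous of classes $ca_1$ and $ca_2$, and that
$$Y_2\cP(g_1)=Y_1\cP(g_2),\qquad\overline{Y_1}\ne\overline{Y_2}.$$
Then
$$\liminf_{x\to\infty}\frac{Z(g_1;x)+Z(g_2;x)}{x}>0.$$
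If $Y_1,Y_2\in\cA^+$ involve only terms $T_mU_k$ with $mk\le t$, where $t\ge3$, then the left side is $\gg1/(t^2\log t)$ with an absolute constant.
\end{proposition}

\begin{proof}
Multiplying both $Y_i$ by the same monomial in the $U_\ell$, we may assume that they lie in $\cA^+$, and we choose $t$ as in the statement. The series $h=Y_2g_1+Y_1g_2$ is holomorphic by Proposition \ref{linear}, so it is lacunary.

Let $\mathbf 1_i$ be the sum of $q^n$ over the positive $n\equiv a_i\pmod\kappa$. Write the part of $g_i$ of positive degree as $\mathbf 1_i+z_i$. Then $z_i$ has $Z(g_i;x)$ nonzero coefficients up to $x$, and in positive degrees
\begin{equation}\label{background}
Y_2\mathbf 1_1+Y_1\mathbf 1_2=h+Y_2z_1+Y_1z_2.
\end{equation}

We compute the left side in a degree $n\equiv ca_1a_2\pmod\kappa$. If $T_mU_k$ occurs in $Y_2$ and $d\mid(m,n)$, then $kmn/d^2\equiv a_1\pmod\kappa$. So the coefficient of $q^n$ in $T_mU_k\mathbf 1_1$ is the number of common divisors of $m$ and $n$. The same holds for the terms of $Y_1$ applied to $\mathbf 1_2$. Writing $\overline{Y_1}+\overline{Y_2}=\sum\lambda_mT_m$, the coefficient of $q^n$ on the left of \eqref{background} is therefore
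$$\sum_{d\mid n}\Lambda_d,\qquad\text{where }\Lambda_d=\sum_{m:\ d\mid m}\lambda_m\in\F_2.$$
We have $\Lambda_d=0$ for $d>t$. Also $\Lambda_d=1$ when $d$ is the largest index with $\lambda_d=1$. Let $d_0$ be the least $d$ with $\Lambda_d=1$; it is prime to $\kappa$.

Let $\mathcal N$ be the set of positive $n_1\equiv ca_1a_2d_0\pmod\kappa$ with no prime factor $\le t$. By Mertens' theorem, $\mathcal N$ has density $\gg1/\log t$. If $n_1\in\mathcal N$, every divisor $d\le t$ of $d_0n_1$ divides $d_0$. By the minimality of $d_0$, the left side of \eqref{background} has coefficient 1 in degree $d_0n_1$.

Since $h$ is lacunary, for all but $o(y)$ of the $n_1\in\mathcal N$ with $n_1\le y$, one of $z_1,z_2$ has a nonzero coefficient in a degree
$$n_1\cdot kmd_0/d^2,\qquad mk\le t,\quad d\mid(m,d_0).$$
The second factor is an integer at most $t^2$ with no prime factor above $t$, so this degree determines $n_1$. Hence $Z(g_1;t^2y)+Z(g_2;t^2y)\gg y/\log t$ for all large $y$.
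\end{proof}

\section{Case $N=1$}\label{levelone}

\begin{proof}[Proof of Theorem \ref{multi}]
Take $\nu=1$ if $s$ and $t$ are divisible by 3, and $\nu=3$ otherwise. Consider
$$g_t=u^{-\nu t/3}=\sum_{n\ge0}p_t(n)q^{\kappa n-\nu t/3}\in R_1(-\nu t/3),$$
and define $g_s$ in the same way. Both lie in $S_1$.

The operator $\cP(g_t)$ is $T_{\nu t/3}$ plus terms of smaller index, and similarly for $\cP(g_s)$. Hence $\cP(g_s)\ne\cP(g_t)$. Apply Proposition \ref{key} to $g_s,g_t$, with $Y_1=\cP(g_s)$ and $Y_2=\cP(g_t)$. For large $x$, each of $Z(g_s;x)$ and $Z(g_t;x)$ is at most the number of $n\le x$ with $p_s(n)p_t(n)$ even. This proves the first assertion.

So at most one odd $t$ divisible by 3, and at most one odd $t$ prime to 3, can have even values of density zero. If $t$ is even, then $1/f_1^t$ is a square, and $p_t(n)$ is even for every odd $n$.
\end{proof}

\section{Case $N=\ell^k$}

An eta-quotient of integral weight has two admissible components, so it can be compared with itself.

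\begin{proof}[Proof of Theorem \ref{primepower}]
We may assume that $k\ge1$, so that $N_0=\ell$. Choose admissible classes $a_1,a_2$ with $a_2\equiv5a_1\pmod8$, and put
$$G_i=U_M\Psi_r^{(a_i)}\in R_\ell(a_iM),\qquad P_i=\cP(G_i).$$
If some $P_i$ is zero, then $G_i$ is lacunary, and \eqref{Zbound} gives the result. Assume that both are nonzero.

Let $\varpi=U_\ell-1$ if $\ell\equiv1\pmod\kappa$, and $\varpi=U_\ell^2-1$ otherwise. Then $\varpi$ is homogeneous of class 1, and it divides every homogeneous $Y\in\cA$ with $\overline Y=0$. Divide $P_1$ and $P_2$ by the highest power of $\varpi$ that divides both, and call the quotients $Y_1$ and $Y_2$. Then $Y_2P_1=Y_1P_2$, and at least one $\overline{Y_i}$ is nonzero.

The class of $Y_i$ is $-a_iM\ell$. So $\overline{Y_i}$ involves only $T_m$ with
$$m\equiv-a_iM\quad\text{or}\quad m\equiv-a_iM\ell\pmod8.$$
These classes are disjoint for $i=1,2$, because $\ell\not\equiv5\pmod8$. Hence $\overline{Y_1}\ne\overline{Y_2}$, and the theorem follows from Proposition \ref{key} and \eqref{Zbound}.
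\end{proof}

\section{Case of General $N$: Even Coefficients}

We first show that setting the $U_\ell$ equal to 1 rarely destroys the deepest part of a pole. Here $\cP$ is taken at level $N_0$, and $g_\rho$ is as in \eqref{family}.

\begin{lemma}\label{deep}
Let $g\in S_N$ and $B>0$, and put $G_\rho=U_Mg_\rho$. For almost all $\rho$, either $G_\rho$ is holomorphic or $\overline{\cP(G_\rho)}$ involves some $T_n$ with $n>B$.
\end{lemma}

\begin{proof}
Series in $q^M$ can be pulled out of $U_M$. Hence
$$G_\rho=H\prod_{Q\mid N_0}D(q^Q)^{\rho_{MQ}},$$
where $H\in S_{N_0}$ does not depend on the coordinates $\rho_{MQ}$. We may restrict attention to those $\rho$ with $H\ne0$. Put $\mu_Q=-\ord_q(w_QG_\rho)$, and fix $\epsilon>0$.

First let only $\tau=\rho_{MQ}$ vary. Since $w_QD(q^Q)=D$, we have $w_QG_\rho=A\,D^\tau$, with $A\ne0$ independent of $\tau$. The part of this series with exponents prime to $N_0$ is
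$$\sum_{\zeta^{N_0}=1}\omega_\zeta\,A(\zeta q)D(\zeta q)^\tau,$$
for constants $\omega_\zeta\in\overline\F_2$ that are not all zero. Each nonzero term has order $-\mu_Q$. By \eqref{nondeg}, Lemma \ref{szem} applies with the valuation $\ord_q$, and its constants do not depend on $A$. We obtain $C>0$ such that, outside a set of $\rho$ of upper density at most $d(N_0)\epsilon$, the following holds for every $Q\mid N_0$:
\begin{equation}\label{coprimeterm}
w_QG_\rho\text{ has a nonzero term }q^{-n}\text{ with }(n,N_0)=1\text{ and }n\ge\mu_Q-C.
\end{equation}

Next let only $\rho_M$ vary. The $\mu_Q$ are then affine functions of $\rho_M$, with distinct nonzero slopes $-\gamma Q$. So, apart from a bounded number of values of $\rho_M$,
\begin{equation}\label{separated}
|\mu_Q|>2C+B,\qquad|\mu_Q-\mu_{Q'}|>C\quad(Q\ne Q').
\end{equation}

Suppose that \eqref{coprimeterm} and \eqref{separated} hold and that $G_\rho$ is not holomorphic. Choose $Q$ with $\mu_Q$ largest, so that $\mu_Q>2C+B$, and take $n$ from \eqref{coprimeterm}. Then $n>B$, and $[Q,n]$ contributes $T_n$ to $\overline{\cP(G_\rho)}$.

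Any other contribution to $T_n$ would come from a term $[Q',nk]$, where $k$ is composed of primes dividing $N_0$. There is none with $Q'\ne Q$, since $n>\mu_{Q'}$. There is none with $Q'=Q$ and $k>1$, since $2n>\mu_Q$. So $T_n$ survives. As $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
It is enough to treat a single coset $r=r_0+192\rho$. Fix a sequence $x_i\to\infty$, and call $\rho$ \emph{exceptional} if $\Ev_r(x_i)=o(x_i)$.

Choose an admissible class $a$ and put $g=\Psi_{r_0}^{(a)}$, so that $G_\rho=U_M\Psi_r^{(a)}$. If $\rho$ is exceptional, then $Z(G_\rho;x_i/2M)=o(x_i)$ by \eqref{Zbound}. In particular $G_\rho$ is not lacunary, so it is not holomorphic.

Let $\rho$ and $\rho'$ both be exceptional. Proposition \ref{key}, with $Y_1=\cP(G_\rho)$ and $Y_2=\cP(G_{\rho'})$, forces
$$\overline{\cP(G_\rho)}=\overline{\cP(G_{\rho'})}.$$
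So all exceptional $\rho$ give one and the same element of $\mathbb T$. Take $B$ larger than every index occurring in that element. By Lemma \ref{deep}, the exceptional set is negligible.

Now suppose that the weight is integral. Choose two admissible classes $a\ne a'$, and apply Lemma \ref{deep} to $g=\Psi_{r_0}^{(a)}+\Psi_{r_0}^{(a')}$. Put $G=U_M\Psi_r^{(a)}$ and $G'=U_M\Psi_r^{(a')}$. For almost all $\rho$, either $G+G'$ is holomorphic or $\overline{\cP(G)}\ne\overline{\cP(G')}$. In the first case $G$ and $G'$ are lacunary, and in the second Proposition \ref{key} applies to them. Either way, \eqref{Zbound} gives $\liminf\Ev_r(x)/x>0$.
\end{proof}

\section{Case of General $N$: Odd Coefficients}\label{oddsec}

For the odd coefficients we turn to the supersingular points, where the order of the pole measures the weight.

\begin{proof}[Proof of Theorem \ref{odd}]
Fix a sequence $x_i\to\infty$. Call a series \emph{sparse} if, for some constant $C\ge1$, it has $o(x_i/\log x_i)$ nonzero coefficients in degrees up to $x_i/C$. Sparse series form a vector space stable under the operators $T_m$ and $U_m$. We show that the $r$ of positive weight for which $F_r$ is sparse form a negligible set.

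\medskip
\emph{Step 1: reductions.} Since $F_{2r}=F_r(q^2)$, the series $F_{2r}$ is sparse if and only if $F_r$ is. If $\mathcal X$ is negligible, so is $\bigcup_{k\ge0}2^k\mathcal X$. It therefore suffices to treat a single coset $r=r_0+192\rho$ in which $r_0$ has an odd coordinate.

The series $\Psi_{r_0}$ then has a nonzero term with odd exponent. If $\beta<3$, its leading term is one. If $\beta=3$, let $\delta_0$ be the least $\delta$ at which $r_0$ has an odd coordinate. Both $c_{r_0}(0)$ and $c_{r_0}(\delta_0)$ are odd, and the corresponding exponents of $\Psi_{r_0}$ differ by the odd number $\nu\delta_0$.

All exponents of $\Psi_{r_0}$ are prime to $\nu$, so $g=\Psi_{r_0}^{(a)}$ is nonzero for some unit $a$. Put $G_\rho=U_Mg_\rho\in S_{N_0}$, and call $\rho$ \emph{exceptional} if $F_r$ is sparse. For such $\rho$, the series $G_\rho$ is sparse as well.

\medskip
\emph{Step 2: there exist a nonzero $Y\in\cA^+$ and $b\ge0$ such that $YG_\rho\in R_{N_0}^b$ for all exceptional $\rho$.} Fix a good prime $p$. By Lemma \ref{serre}, $T_p$ annihilates every sparse holomorphic element of $S_{N_0}$. So if every exceptional $G_\rho$ is holomorphic, we may take $Y=T_p$.

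Otherwise, fix one exceptional $G_*$ with $P_*=\cP(G_*)\ne0$, and choose $b$ with $G_*\in R_{N_0}^b$. Let $\rho$ be exceptional. Choose a monomial $U$ in the $U_\ell$ such that $UP_*$ and $U\cP(G_\rho)$ lie in $\cA^+$. The series
$$UP_*\,G_\rho+U\cP(G_\rho)\,G_*$$
is sparse, and it is holomorphic by Proposition \ref{linear}. Hence $T_p$ annihilates it. Since $U$ is invertible,
$$T_pP_*\,G_\rho=T_p\cP(G_\rho)\,G_*.$$
The right side lies in $R_{N_0}^b$, by (F4). We take $Y$ to be $T_pP_*$ times a fixed monomial in the $U_\ell$ that clears its denominators.

\medskip
\emph{Step 3: conclusion.} The operator $YU_M$ is nonzero on Laurent series. Indeed, if $n$ is a high power of $N$, then $T_mU_kU_M$ sends $q^{-n}$ to $q^{-mn/kM}$, and these exponents are distinct for the different terms $T_mU_k$ of $Y$.

By \eqref{subst}, we can therefore write $YU_M=\sigma_1+\dots+\sigma_s$ with $s\ge1$. Here the $\sigma_i$ are distinct substitutions whose roots of unity have order prime to $\kappa$. Thus
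$$YG_\rho=\sum_{i=1}^s\sigma_i(g)\prod_{\delta\mid N}\sigma_i\big(D(q^\delta)\big)^{\rho_\delta}.$$
Each $\sigma_i(g)$ is nonzero, and each $\sigma_i(D(q^\delta))$ has valuation $-\gamma/\nu$ by (F4).

Fix $\epsilon>0$. Apply Lemma \ref{szem} in the variable $\rho_1$, with $y_i=\sigma_i(D)$ and the valuation $v$; this is allowed by \eqref{nondeg}. Outside a set of $\rho$ of upper density at most $\epsilon$, we get
$$v(YG_\rho)\le C+\min_iv(\sigma_ig)-\frac\gamma\nu\sum_{\delta\mid N}\rho_\delta.$$
If $\rho$ is exceptional, the left side is at least $-b$ by Step 2. So the weight of $F_r$ is at most a constant independent of $\rho$. The vectors whose weight is positive and below a given constant form a negligible set. Since $\epsilon$ was arbitrary, the theorem is proved.
\end{proof}

\section{Future Directions}

The following problems mark the limits of the method.

\begin{enumerate}
\item Remove the exceptions in Theorem \ref{multi}. No nonzero element of $\mathbb T$ makes $g_t$ holomorphic, by Proposition \ref{linear}, so our argument says nothing about $p_t$ in isolation.
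\item Obtain a lower bound in Theorem \ref{multi} that does not decay with $t$. The conjectured proportion of even values of each $p_t$ with $t$ odd is $1/2$.
\item Treat levels divisible by 3. When $3\nmid e$, the operator $U_3$ annihilates $\Psi_r$, so it cannot play the part that $U_\ell$ plays in Section \ref{principal}. The 6-regular partitions studied in \cite{KZ} are of this type.
\item Extend Theorem \ref{odd} to negative weight. Such eta-quotients vanish at the supersingular points, so Step 3 gives no information. At level one, the extension would be a lower bound of order $x/\log x$ for the odd values of multipartition functions, for arbitrarily large $x$.
\end{enumerate}

Positive odd density appears to need a different idea. Our relations compare eta-quotients with holomorphic forms, and those are always lacunary.

\begin{thebibliography}{99}

\bibitem{AK} S. Ahlgren and B. Kim: \emph{Mock theta functions and weakly holomorphic modular forms modulo 2 and 3}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015), 111--129.

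\bibitem{AL} A. O. L. Atkin and J. Lehner: \emph{Hecke operators on $\Gamma_0(m)$}, Math. Ann. \textbf{185} (1970), 134--160.

\bibitem{BGS} J. Bella\"iche, B. Green, and K. Soundararajan: \emph{Non-zero coefficients of half-integral weight modular forms mod $\ell$}, Res. Math. Sci. \textbf{5} (2018).

\bibitem{Bez} J.-P. B\'ezivin: \emph{Une g\'en\'eralisation du th\'eor\`eme de Skolem--Mahler--Lech}, Quart. J. Math. Oxford \textbf{40} (1989), 133--138.

\bibitem{Chen} S.-C. Chen: \emph{On the density of the odd values of the partition function and the $t$-multipartition function}, J. Number Theory \textbf{225} (2021).

\bibitem{CMSZ} T. Cotron, A. Michaelsen, E. Stamm, and W. Zhu: \emph{Lacunary eta-quotients modulo powers of primes}, Ramanujan J. \textbf{53} (2020).

\bibitem{Igusa} J. Igusa: \emph{Kroneckerian model of fields of elliptic modular functions}, Amer. J. Math. \textbf{81} (1959), 561--577.

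\bibitem{JKZ} S. D. Judge, W. J. Keith, and F. Zanello: \emph{On the density of the odd values of the partition function}, Ann. Comb. \textbf{22} (2018), 583--600.

\bibitem{JZ} S. D. Judge and F. Zanello: \emph{On the density of the odd values of the partition function, II: An infinite conjectural framework}, J. Number Theory \textbf{188} (2018).

\bibitem{KM} N. Katz and B. Mazur: ``Arithmetic Moduli of Elliptic Curves,'' Princeton University Press (1985).

\bibitem{KZ} W. J. Keith and F. Zanello: \emph{Parity of the coefficients of certain eta-quotients}, J. Number Theory \textbf{235} (2022); arXiv:2010.09881.

\bibitem{Lang} S. Lang: ``Elliptic Functions,'' second edition, Springer (1987).

\bibitem{Ono} K. Ono: ``The Web of Modularity,'' CBMS Regional Conference Series \textbf{102}, Amer. Math. Soc. (2004).

\bibitem{PS} T. R. Parkin and D. Shanks: \emph{On the distribution of parity in the partition function}, Math. Comp. \textbf{21} (1967), 466--480.

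\bibitem{Radu} C.-S. Radu: \emph{A proof of Subbarao's conjecture}, J. Reine Angew. Math. \textbf{672} (2012), 161--175.

\bibitem{Serre} J.-P. Serre: \emph{Divisibilit\'e de certaines fonctions arithm\'etiques}, Enseign. Math. \textbf{22} (1976), 227--260.

\bibitem{Sz} E. Szemer\'edi: \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. \textbf{27} (1975), 199--245.

\bibitem{Wang} L. Wang: \emph{New lower bounds for even and odd values of the partition function}, arXiv:2611.10899.

\bibitem{Zded} F. Zanello: \emph{Deducing the positive odd density of $p(n)$ from that of a multipartition function: An unconditional proof}, arXiv:2103.09933.

\bibitem{Zeven} F. Zanello: \emph{On the number of even values of an eta-quotient}, arXiv:2210.09451.

\end{thebibliography}

\end{document}
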